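# The sharp local semicircle law in the Gaussian domain of attraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the bulk local semicircle law, down to the eigenvalue spacing, for real symmetric Wigner matrices whose entries lie in the domain of attraction of the normal law. Finite variance suffices and is not even required. The error is a fluctuation of order $1/(N\eta)$ in every $L^p$, without logarithms, plus an explicit deterministic term whose order is optimal. We deduce optimal eigenvector delocalization under finite variance. With a criterion of Bourgade and Huang, we also obtain fixed-energy bulk universality in the whole domain of attraction. Both consequences hold as well for Erdős–Rényi graphs of mean degree $\gg\log N$.

## 1. Introduction

Let $H=(h_{ij})$ be a real symmetric $N\times N$ matrix whose entries on and above the diagonal are independent and have mean zero. For $z=E+i\eta$ with $\eta>0$, put
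$$G(z)=(H-z)^{-1},\qquad m(z)=N^{-1}\operatorname{Tr}G(z).$$
Let $m_{sc}$ be the Stieltjes transform of the semicircle law.

### 1.1 Known results

Write $h_{ij}=X_{ij}/\sqrt N$. Von Soosten and Warzel [15] used random characteristics to prove $|m-m_{sc}|\le N^{\varepsilon}(N\eta)^{-1/2}$ with high probability in the bulk, for entries with a regular sub-Gaussian density. The strongest results we know of are the following.

* **At least four moments.** After the work of Erdős, Schlein and Yau [7], the rate $1/(N\eta)$ was obtained up to logarithms by Erdős, Yau and Yin [8]. Cacciapuoti, Maltsev and Schlein [6] removed the logarithms for sub-Gaussian entries. Götze, Naumov and Tikhomirov [9] obtained this rate under a finite fourth moment.

* **$2+\varepsilon$ moments.** Aggarwal [1] proved the bulk bound $(\log N)^{C}\big((N\eta)^{-1/2}+N^{-c\varepsilon}\big)$ for $N\eta\ge(\log N)^{8\log\log N}$, and remarked that the first term could be improved to $(N\eta)^{-1}$. He deduced delocalization up to logarithms and bulk universality. He left open the case of i.i.d. entries with only a finite variance. In that case Johansson [13] had proved universality for complex Hermitian matrices with a Gaussian component of order one.

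* **Erdős–Rényi graphs of mean degree $d$.** He, Knowles and Marcozzi [10] proved a local law and $N^{-1/2+\varepsilon}$ delocalization for $d\ge C\log N$. Henheik and Knowles [12] proved optimal (isotropic) delocalization for $d\ge C(\log N)^2$ and bulk universality for $d\ge(\log N)^{2+\varepsilon}$.

### 1.2 Results

Let $\tilde h_{ij}$ be the difference of two independent copies of $h_{ij}$. Define
$$\Lambda=\frac1N+\max_{i<j}\Big\{\big|1-N\mathbb E[h_{ij}^2;|h_{ij}|\le1]\big|+N\mathbb E\big[h_{ij}^4\wedge|h_{ij}|\big]\Big\}+\max_i\mathbb E\big[h_{ii}^2\wedge|h_{ii}|\big],$$
$$\Phi(\lambda)=\min_{i<j}N\,\mathbb E\big[1\wedge\lambda\tilde h_{ij}^2\big].$$
We assume a Lindeberg-type condition and a non-degeneracy condition.

* **(H1)** $\Lambda\to0$ as $N\to\infty$.
* **(H2)** For every $D$ there is $C_D$ such that $e^{-\Phi(\lambda)}\le C_D\lambda^{-D}$ for all $N$ and $1\le\lambda\le N$.

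For optimal delocalization we use the following condition. It implies (H2), since $\Phi$ is nondecreasing.

* **(H3)** There are $c>0$ and $\ell_N$ with $\ell_N/\log N\to\infty$ such that $\Phi(\lambda)\ge c\lambda$ for $1\le\lambda\le\ell_N$ and large $N$.

**Proposition 1.1 (examples).**

1. Let $h_{ij}=X_{ij}/\sqrt N$, where the off-diagonal $X_{ij}$ have variance one and the family of all $X_{ij}^2$ is uniformly integrable. This includes every i.i.d. law of mean zero and variance one. Then (H1) and (H3) hold. If $\sup\mathbb E|X_{ij}|^q<\infty$ for some $q\in(2,4]$, then $\Lambda\le CN^{1-q/2}$.
2. Let the $X_{ij}$ be i.i.d. copies of a centered nondegenerate $X$ in the domain of attraction of the normal law. That is, $\ell(x)=\mathbb E[X^2;|X|\le x]$ is slowly varying. Let $h_{ij}=X_{ij}/b_N$, where $b_N\to\infty$ and $N\ell(b_N)/b_N^2\to1$. Then (H1) and (H2) hold.
3. Let $A$ be the adjacency matrix of $\mathbb G(N,\mathsf p)$, with $\mathsf p\le1/2$ and $d:=N\mathsf p(1-\mathsf p)\gg\log N$. Then $H=(A-\mathbb EA)/\sqrt d$ satisfies (H1) and (H3), and $\Lambda\le 2/d$.

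Fix $\kappa\in(0,1)$ and let $I=[-2+\kappa,2-\kappa]$. We write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm.

**Theorem 1.2 (local law).** Assume (H1) and (H2). There are constants $C$, $N_0$ and $(C_p)_{p\ge1}$ such that for $N\ge N_0$, $E\in I$, $0<\eta\le1$ and $p\ge1$,
$$\Big\|\big(|m(z)-m_{sc}(z)|-C\Lambda\big)_+\Big\|_p\le\frac{C_p}{N\eta},\qquad \max_{i,j}\|G_{ij}(z)\|_p\le C_p\Big(1+\frac1{N\eta}\Big).\tag{1.1}$$
Moreover, for all $\varepsilon,D>0$ and large $N$, with probability at least $1-N^{-D}$,
$$|m(z)-m_{sc}(z)|\le C\Lambda+\frac{N^\varepsilon}{N\eta}\qquad\text{for all }E\in I,\ N^{-1}\le\eta\le1.\tag{1.2}$$

In particular, $m-m_{sc}\to0$ in every $L^p$ whenever $N\eta\to\infty$, however slowly. The term $1/(N\eta)$ is the size of the fluctuations for the GOE. The other term is also optimal.

**Theorem 1.3 (sharpness).** Let the $\sqrt N h_{ij}$ be i.i.d. copies of a symmetric $X$ with $\mathbb EX^2=1$ and $\mathbb EX^4=\infty$. Then $\mathbb E|m(i)-m_{sc}(i)|\ge c\Lambda$ for large $N$.

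For example, if $\mathbb P(|X|>x)\asymp x^{-\alpha}$ with $2<\alpha<4$, then $\Lambda\asymp N^{1-\alpha/2}$.

**Theorem 1.4 (eigenvectors and universality).** Assume (H1) and (H2), and let $\varepsilon,D>0$.

(a) For large $N$, with probability at least $1-N^{-D}$, every unit eigenvector $u$ with eigenvalue in $I$ satisfies $\max_i|u_i|\le N^{-1/2+\varepsilon}$.

(b) Under (H3), the same holds with the bound $C_D\sqrt{(\log N)/N}$.

(c) Let $E=E_N\in I$ and $\sigma=\frac12\sqrt{4-E^2}$. If $\lambda_j$ are the eigenvalues of $H$, then $\sum_j\delta_{N\sigma(\lambda_j-E)}$ converges in distribution, in the vague topology, to the $\mathrm{Sine}_1$ process of intensity $1/\pi$.

**Corollary 1.5.** In the setting of Proposition 1.1(3), conclusions (b) and (c) also hold for the uncentered matrix $A/\sqrt d$.

**What is new.** Theorem 1.2 removes the $2+\varepsilon$ moment assumption, allows infinite variance, reaches the scale $1/N$, and gives the sharp error below four moments. With four moments, and in particular in the setting of [15], $\Lambda=O(1/N)$ and we recover the known optimal rate. Theorem 1.4(c) settles the finite-variance question of [1]. Corollary 1.5 lowers the degree thresholds of [12], for universality and for entrywise delocalization, to $d\gg\log N$. We do not treat the spectral edge or variance profiles.

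Condition (H2) cannot be dropped. For $1\ll d\le(1-\varepsilon)\log N$, (H1) holds, but isolated vertices create an eigenvalue of diverging multiplicity, so (1.1) fails. In the domain of attraction of a stable law of index less than $2$, even the global limit is not the semicircle [3].

### 1.3 Method

The main task is to bound all moments of the resolvent entries at scale $1/N$. Section 3 bounds the quadratic form in Schur's formula from below, which needs no information on upper tails. Section 4 closes the argument by deleting about $N\eta$ random rows. The resulting sum is controlled by two martingales, one for each direction of time. Section 5 obtains the sharp error by integration by parts.

Lower bounds on the Schur quadratic form go back to [7]. Bordenave and Guionnet [4] used them, with Gaussian linearization, for heavy tails. The monotonicity in $\eta$ appears in [2, 6]. Section 5 adapts the recursive moment estimates of [11, 14]. Universality is derived through loop equations, as in [5, 12].

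The universality statements use one theorem from the preprint [5], quoted in Section 7. Everything else uses only textbook results.

## 2. Preliminaries

Throughout Sections 2–5, we assume (H1) and (H2), $E\in I$, $0<\eta\le 1$, and $N$ so large that $\Lambda\le1$. Constants may depend on $\kappa$ and on the constants in the hypotheses. Dependence on $p$ or $D$ is shown by a subscript. Put
$$\Psi=\frac1{N\eta},\qquad \rho=\inf_{E\in I,\ 0<\eta\le1}\operatorname{Im}m_{sc}(z)\in(0,1).$$
Recall that $|m_{sc}|\le1$. Every off-diagonal entry $h$ satisfies
$$\mathbb E[h^2;|h|\le1]\le\frac2N,\qquad \mathbb E[h^4;|h|\le1]+\mathbb E[|h|;|h|>1]\le\frac\Lambda N.\tag{2.1}$$
Let $\Pi=1+zm+m^2=(m-m_{sc})(m+z+m_{sc})$. The last factor has imaginary part at least $\rho$, so
$$|m-m_{sc}|\le|\Pi|/\rho.\tag{2.2}$$

**Minors.** For $S\subset\{1,\dots,N\}$, let $H^{(S)}$ be $H$ with the rows and columns in $S$ removed. Let $G^{(S)}$ be its resolvent, extended by zeros to an $N\times N$ matrix. Write $\mathbb E_S,\mathbb P_S$ for conditioning on $H^{(S)}$, and put
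$$m^{(S)}=\frac1N\operatorname{Tr}G^{(S)},\qquad Q^{(S)}=\frac1N\sum_{j=1}^N|G^{(S)}_{jj}-m_{sc}|,\qquad Q=Q^{(\emptyset)}.$$
We use Ward's identity $\sum_j|G_{ij}|^2=\operatorname{Im}G_{ii}/\eta$ and the identity $G_{jj}-G^{(\{i\})}_{jj}=G_{ij}^2/G_{ii}$. Removing one index at a time, they give
$$\sum_j|G_{jj}-G_{jj}^{(S)}|\le|S|/\eta.\tag{2.3}$$

For fixed $E$, define the events
$$\Omega_\eta=\{Q(E+iy)\le\rho/16\ \ \forall y\in[\eta,1)\},\qquad \Omega^S_\eta=\{Q^{(S)}(E+iy)\le\rho/8\ \ \forall y\in[\eta,1)\}.$$
For $\eta=1$ both are the whole space. By (2.3),
$$\Omega_\eta\subset\Omega_\eta^S\quad\text{if }|S|\Psi\le\rho/16.\tag{2.4}$$
On $\Omega^S_\eta$, including when $\eta=1$,
$$\frac1N\sum_j|G_{jj}^{(S)}(z)|\le2,\qquad\operatorname{Im}\big(z+m^{(S)}(z)\big)\ge\rho/2.\tag{2.5}$$

**Blocks.** Let $T\subset S$ with $|T|\in\{1,2\}$, and let $V$ consist of the columns $v_i$, $i\in T$, of $H$. Define
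$$\Gamma_T^S(z)=\sup_\Theta\big\|(\Theta-z-V^{\mathsf T}G^{(S)}V)^{-1}\big\|,\qquad\Gamma_T=\Gamma_T^T,$$
where $\Theta$ ranges over real symmetric $|T|\times|T|$ matrices. By Schur's formula, this is the supremum of the norm of the $T\times T$ block of $G^{(S\setminus T)}$ over all values of the $T\times T$ block of $H$.

The resolvent of any symmetric matrix satisfies
$$\|\partial_\eta G_{TT}\|=\|(G^2)_{TT}\|\le\|(G^*G)_{TT}\|\le\|G_{TT}\|/\eta.\tag{2.6}$$
Integrating this gives the second of the bounds
$$\Gamma_T^S(z)\le1/\eta,\qquad\Gamma_T^S(E+i\eta)\le s\,\Gamma_T^S(E+is\eta)\quad(s\ge1).\tag{2.7}$$

## 3. A small-ball estimate

**Lemma 3.1.** Let $\lambda\ge1$, and let $B\ge0$ be a deterministic real symmetric $N\times N$ matrix with $\lambda\|B\|\le N$. Suppose $J=\{j:B_{jj}\ge\rho/2\}$ has at least $N/2$ elements. Let $\xi\in\mathbb R^N$ have independent coordinates, each $\xi_j$ with $j\in J$ being distributed as an off-diagonal entry of $H$ plus a constant. Then
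$$\mathbb E\exp\big(-\tfrac\lambda2\xi^{\mathsf T}B\xi\big)\le Ce^{-c\Phi(\lambda)}.$$

*Proof.* Let $\gamma\sim\mathcal N(0,\lambda B)$. Let $\varphi_j$ be the characteristic function of $\xi_j$, and $\tilde\xi_j$ its symmetrization. We have
$$|\varphi_j(t)|\le e^{-(1-|\varphi_j(t)|^2)/2}=e^{-\mathbb E\sin^2(t\tilde\xi_j/2)}.$$
Hence
$$\mathbb Ee^{-\lambda\xi^{\mathsf T}B\xi/2}=\mathbb E\prod_j\varphi_j(\gamma_j)\le\mathbb Ee^{-\chi(\gamma)^2},\qquad \chi(t):=\Big(\sum_{j\in J}\mathbb E\big[\sin^2(t_j\tilde\xi_j/2);|\tilde\xi_j|\le2\big]\Big)^{1/2}.$$

By (2.1), $\mathbb E[\tilde\xi_j^2;|\tilde\xi_j|\le2]\le C/N$ and $\mathbb P(|\tilde\xi_j|>2)\le2/N$. The first bound and the triangle inequality in $L^2$ show that $\chi$ is $CN^{-1/2}$-Lipschitz. Since $\lambda\|B\|\le N$, the variable $\chi(\gamma)$ is a $C$-Lipschitz function of a standard Gaussian vector. The second bound gives
$$\mathbb E\chi(\gamma)^2=\frac12\sum_{j\in J}\mathbb E\big[1-e^{-\lambda B_{jj}\tilde\xi_j^2/2};|\tilde\xi_j|\le2\big]\ge c\Phi(\lambda)-C.$$
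By the Gaussian Poincaré inequality, $\bar\chi=\mathbb E\chi(\gamma)$ satisfies $\bar\chi^2\ge c\Phi(\lambda)-C$. Gaussian concentration now gives
$$\mathbb Ee^{-\chi(\gamma)^2}\le e^{-\bar\chi^2/4}+\mathbb P(\chi(\gamma)\le\bar\chi/2)\le Ce^{-c\Phi(\lambda)}.\qquad\square$$

**Lemma 3.2.** Let $N\eta\ge16/\rho$ and $\Gamma=\Gamma_T^S(z)$. The following hold on $\Omega_\eta^S$.

(a) $\mathbb P_S(\Gamma>u)\le Ce^{\lambda/u-c\Phi(\lambda)}$ for $u\ge1$ and $1\le\lambda\le N\eta$.

(b) $\mathbb E_S\Gamma^p\le C_p$ for every $p\ge1$.

(c) Under (H3), there are constants $K_0$ and $L_D$ such that $\mathbb P_S(\Gamma>K_0)\le N^{-D}$ whenever $N\eta\ge L_D\log N$ and $N\ge N_0(D)$.

*Proof.* For $\eta=1$ we have $\Gamma\le1$, so assume $\eta<1$.

(a) The matrix $B=\operatorname{Im}G^{(S)}$ is real, satisfies $0\le B\le1/\eta$, and vanishes on the coordinates in $S$. For $i\in T$, let $d_i$ be the distance from $B^{1/2}v_i$ to the span of $\{B^{1/2}v_j:j\in T\setminus\{i\}\}$. The inverse of the Gram matrix $V^{\mathsf T}BV$ has diagonal entries $d_i^{-2}$. Taking imaginary parts in the definition of $\Gamma$ therefore gives
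$$\Gamma\le\lambda_{\min}(V^{\mathsf T}BV)^{-1}\le\sum_{i\in T}d_i^{-2},$$
with the convention $1/0=\infty$.

Fix $i\in T$, and condition also on the entries outside $S$ of the other column, if there is one. Then $d_i^2=v_i^{\mathsf T}B'v_i$, where $B'=B^{1/2}(1-\mathsf P)B^{1/2}$ and $\mathsf P$ is a fixed orthogonal projection of rank at most one. We have $0\le B'\le B$ and $\operatorname{Tr}(B-B')\le1/\eta$. Thus
$$\frac1N\sum_j|B'_{jj}-\operatorname{Im}m_{sc}|\le Q^{(S)}+\Psi\le\rho/4.\tag{3.1}$$
So $B'_{jj}\ge\rho/2$ for at least $N/2$ indices, all of them outside $S$. Lemma 3.1 and Markov's inequality give $\mathbb P_S(d_i^2<2/u)\le Ce^{\lambda/u-c\Phi(\lambda)}$. Sum over $i\in T$.

(b) For $1\le s<1/\eta$, use (2.7) and apply (a) at $E+is\eta$ with $\lambda=u=s$. By (H2),
$$\mathbb P_S(\Gamma>s^2)\le Ce^{-c\Phi(s)}\le C_Ds^{-D}.$$
For $s\ge1/\eta$ this probability is zero. Integrate the tail.

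(c) Take $\lambda=L_D\log N$. For large $N$, (H3) gives $c\Phi(\lambda)\ge c'\lambda$ with $c'$ independent of $D$. Apply (a) with $u=K_0=\max(1,2/c')$ and choose $L_D$ large. $\square$

## 4. Deleting random rows

Call $\psi:\mathbb C\to\mathbb R$ *admissible* if it is $1$-Lipschitz and $\psi(0)=0$. Put $\langle\psi\rangle^{(S)}=N^{-1}\sum_j\psi(G^{(S)}_{jj})$ and $\langle\psi\rangle=\langle\psi\rangle^{(\emptyset)}$.

Let $0<\varepsilon<1$, and let $r$ be an integer with $1\le r\le\varepsilon N\eta$. Choose distinct indices $i_1,\dots,i_r$ uniformly at random, independently of $H$. Set
$$S_k=\{i_1,\dots,i_k\},\qquad g_k=G^{(S_{k-1})}_{i_ki_k},\qquad a_k=1-\frac{k-1}N.$$
Let $\mathbb E_k$ denote expectation conditional on all the indices and on $H^{(S_k)}$. By (2.3),
$$|\langle\psi\rangle^{(S_k)}-\langle\psi\rangle|\le\varepsilon\qquad(0\le k\le r).\tag{4.1}$$

**Lemma 4.1.** If $\psi$ is admissible and $|\psi|\le M$, then
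$$\mathbb P\Big(\Big|\langle\psi\rangle-\frac1r\sum_{k=1}^ra_k\mathbb E_k\psi(g_k)\Big|>3\varepsilon\Big)\le4e^{-\varepsilon^2r/(2M^2)}.$$

*Proof.* First condition on $H$ and reveal $i_1,i_2,\dots$ in order. Then
$$a_k\psi(g_k)-\langle\psi\rangle^{(S_{k-1})},\qquad k=1,\dots,r,$$
are martingale differences. Next condition instead on the indices and reveal $H^{(S_r)},H^{(S_{r-1})},\dots,H$. Then
$$a_k\psi(g_k)-a_k\mathbb E_k\psi(g_k),\qquad k=r,\dots,1,$$
are martingale differences. In both cases each difference lies, given the past, in an interval of length $2M$. By the Azuma–Hoeffding inequality, each of the two averages exceeds $\varepsilon$ in absolute value with probability at most $2e^{-\varepsilon^2r/(2M^2)}$. Subtract the averages and use (4.1). $\square$

**Lemma 4.2.** There is a constant $C_0$ with the following property. Let $0<\varepsilon\le\rho/16$, $\Lambda\le\varepsilon^4$ and $\Psi\le\varepsilon^2$. Suppose $M\ge1$ and $\tau\in[0,\varepsilon]$ satisfy $\mathbb E_S(\Gamma^S_{\{i\}}(z)-M)_+\le\tau$ on $\Omega_\eta^S$, for all $S$ and $i\in S$. Then
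$$\mathbb P\big(\Omega_\eta\cap\{Q(z)>C_0\sqrt\varepsilon\}\big)\le\frac\tau\varepsilon+16\exp\Big(-\frac{\varepsilon^3N\eta}{4M^2}\Big).\tag{4.2}$$

*Proof.* Constants in this proof do not depend on $\varepsilon$, $M$ or $\tau$. Take $r=\lfloor\varepsilon N\eta\rfloor\ge\varepsilon N\eta/2$. On $\Omega_\eta$, all the events $\Omega_\eta^{S_k}$ hold by (2.4). Since $|g_k|\le\Gamma^{S_k}_{\{i_k\}}$, we have there
$$\mathbb E_k|g_k|^2\le C,\qquad\mathbb E_k(|g_k|-M)_+\le\varepsilon.\tag{4.3}$$

*Step 1: sampling.* By (2.4) and the hypothesis, $\mathbb E[(|G_{jj}|-M)_+;\Omega_\eta]\le\tau$ for each $j$. Hence, on $\Omega_\eta$ and outside an event of probability at most $\tau/\varepsilon$,
$$\frac1N\sum_j(|G_{jj}|-M)_+\le\varepsilon.$$
Consider the four admissible functions
$$\psi_1(x)=(|x|-1/\varepsilon)_+,\quad\psi_2(x)=\operatorname{Re}x,\quad\psi_3(x)=\operatorname{Im}x,\quad\psi_4(x)=|x-m_{sc}|-|m_{sc}|.$$
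Clipping their values to $[-M,M]$ changes them by at most $(|x|-M)_+$. Apply Lemma 4.1 to the clipped functions, and use (4.3) and $0\le1-a_k\le\varepsilon$. On $\Omega_\eta$, outside an event whose probability is at most the right side of (4.2), we get
$$\Big|\langle\psi_l\rangle-\frac1r\sum_k\mathbb E_k\psi_l(g_k)\Big|\le C\varepsilon\qquad(l=1,\dots,4).\tag{4.4}$$

Fix a realization in $\Omega_\eta$ satisfying (4.4). Since $\psi_1(x)\le\varepsilon|x|^2$, the bounds (4.3), (4.4) and (4.1) imply
$$\langle\psi_1\rangle^{(S_k)}\le C\varepsilon\quad\text{for all }k.\tag{4.5}$$

*Step 2: one row.* Fix $k$ and write $i=i_k$, $S=S_k$, $R=G^{(S)}$. Under $\mathbb E_k$ the matrix $R$ is frozen, and it satisfies (2.5) and (4.5). Schur's formula reads
$$g_k=-\frac1{z+m^{(S)}+Z},\qquad Z=v_i^{\mathsf T}Rv_i-m^{(S)}-h_{ii}.$$
For $j\notin S$ write $h_{ij}\mathbf 1(|h_{ij}|\le1)=x_j+\mu_j$, where $\mathbb Ex_j=0$ and $\mu_j$ is constant. Set $x_j=\mu_j=0$ for $j\in S$. This truncation changes $v_i^{\mathsf T}Rv_i$ with conditional probability at most $\Lambda$. For $j\notin S$,
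$$|\mu_j|\le\Lambda/N,\qquad|\mathbb Ex_j^2-1/N|\le2\Lambda/N,\qquad\mathbb Ex_j^4\le16\Lambda/N.$$
Using $\|R\|\le1/\eta$ for the first bound, and Ward's identity with (2.5) for the second,
$$\mathbb E_k|2\mu^{\mathsf T}Rx+\mu^{\mathsf T}R\mu|\le C\Psi,\qquad\mathbb E_k\Big|\sum_{j\ne l}x_jR_{jl}x_l\Big|^2\le C\Psi.$$
For the diagonal part, split $R_{jj}$ into a term of modulus at most $1/\varepsilon$ and a term of modulus $\psi_1(R_{jj})$. Estimate the first contribution in $L^2$, and the second in $L^1$ using (4.5). This gives
$$\mathbb E_k\Big|\sum_j(x_j^2-1/N)R_{jj}\Big|\le C\big(\Lambda+\sqrt\Lambda/\varepsilon+\varepsilon\big).$$
Finally, $\mathbb E|h_{ii}|\le2\sqrt\Lambda$. Altogether $\mathbb E_k[|Z|\wedge1]\le C\varepsilon$.

Let $w_k=-1/(z+m^{(S_k)})$, so that $|w_k|\le2/\rho$. Since $g_k-w_k=g_kw_kZ$,
$$|g_k-w_k|\le C(1+|g_k|)(|Z|\wedge1).$$
By Cauchy–Schwarz and (4.3), $\mathbb E_k|g_k-w_k|\le C\sqrt\varepsilon$.

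*Step 3: conclusion.* Let $w=-1/(z+m)$. By (2.3) and (2.5), $|w_k-w|\le C\varepsilon$. So (4.4) gives $|\langle\psi_l\rangle-\psi_l(w)|\le C\sqrt\varepsilon$. For $l=2,3,4$ this says
$$|m-w|\le C\sqrt\varepsilon,\qquad Q\le|w-m_{sc}|+C\sqrt\varepsilon.$$
As $\Pi=(z+m)(m-w)$, (2.2) gives $|m-m_{sc}|\le C\sqrt\varepsilon$. Hence $Q\le C\sqrt\varepsilon$. $\square$

**Proposition 4.3.** There are constants $L\ge32/\rho$ and $N_0$ such that, for $N\ge N_0$, $N\eta\ge L$ and every $D>0$,
$$\mathbb P(\Omega_\eta^c)\le C_D\Psi^D.$$
Under (H3), $\mathbb P(\Omega_\eta^c)\le N^{-D}$ whenever $N\eta\ge L'_D\log N$ and $N\ge N_0(D)$, for a constant $L'_D$.

*Proof.* Fix $\varepsilon\le\rho/16$ with $C_0\sqrt\varepsilon\le\rho/32$. Choose $N_0$ so that $\Lambda\le\varepsilon^4$ for $N\ge N_0$. Let
$$\mathcal B_y=\Omega_y\cap\{Q(E+iy)>\rho/32\}.$$
By Lemma 3.2(b), Lemma 4.2 applies at $E+iy$ with $M=(Ny)^{1/4}$ and $\tau=\inf_{p\ge2}C_pM^{1-p}$, provided $Ny\ge L$ for a large constant $L$. Thus $\mathbb P(\mathcal B_y)\le C_D(Ny)^{-D}$.

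By (2.6) and $|m_{sc}'(E+iy)|\le1/y$, we have $|\partial_yQ(E+iy)|\le(Q+2)/y$ almost everywhere. Put $q=1+\rho/100$. It follows that $Q(E+iy)\le\rho/32$ implies $Q(E+iy')\le\rho/16$ for all $y'\in[y/q,y]$.

Let $y_k=\min(q^k\eta,1)$ for $0\le k\le n$, where $n$ is the first index with $y_n=1$. If $\Omega_\eta$ fails, then $Q(E+iy_k)>\rho/32$ for some $k$. For the largest such $k$, the event $\Omega_{y_k}$ holds. Therefore $\Omega_\eta^c\subset\bigcup_k\mathcal B_{y_k}$, and summing a geometric series proves the first claim.

Under (H3), Lemma 3.2(c) and $\Gamma\le N$ allow $M=K_0$ and $\tau=N^{-D-2}$ once $Ny\ge L_D'\log N$. For $L_D'$ and $N$ large, (4.2) gives $\mathbb P(\mathcal B_y)\le N^{-D-1}$. There are $O(\log N)$ scales $y_k$. $\square$

**Corollary 4.4.** For $N\ge N_0$ and $0<\eta\le1$, we have $\|\Gamma_T(z)\|_p\le C_p(1+\Psi)$.

*Proof.* By (2.7) we may assume $\eta\ge1/N$. For $L\le s<1/\eta$, use (2.7), (2.4), and Lemma 3.2(a) at $E+is\eta$ with $\lambda=u=s$:
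$$\mathbb P(\Gamma_T(z)>s^2)\le\mathbb P(\Omega_{s\eta}^c)+Ce^{-c\Phi(s)}\le C_Ds^{-D}.$$
For $s\ge1/\eta$ the probability is zero. $\square$

This proves the second bound in (1.1). In particular $\|m\|_p\le C_p(1+\Psi)$, which proves the first bound when $N\eta\le L$.

## 5. Proof of Theorem 1.2

### 5.1 Integration by parts

For $f\in C^3(\mathbb R)$, let $\|f\|_*=\max_{0\le k\le3}\sup_x|f^{(k)}(x)|$.

**Lemma 5.1.** If $h$ is an off-diagonal entry, then
$$\Big|\mathbb Ehf(h)-\frac1N\mathbb Ef'(h)\Big|\le\frac CN\Big(\sqrt\Lambda\,\mathbb E|f''(h)|+\Lambda\|f\|_*\Big).$$
If $h$ is a diagonal entry, then $|\mathbb Ehf(h)|\le2\Lambda\|f\|_*$.

*Proof.* Taylor's formula gives
$$\big|hf(h)-hf(0)-\mathbf 1(|h|\le1)\big(h^2f'(0)+\tfrac12h^3f''(0)\big)\big|\le2(h^4\wedge|h|)\|f\|_*.$$
By (2.1) and Cauchy–Schwarz, $\mathbb E[|h|^3;|h|\le1]\le\sqrt{2\Lambda}/N$. Hence
$$|\mathbb Ehf(h)-N^{-1}f'(0)|\le CN^{-1}\big(\sqrt\Lambda|f''(0)|+\Lambda\|f\|_*\big).$$
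Since $\mathbb Eh=0$ and $\Lambda\ge1/N$, we also have
$$|\mathbb Ef'(h)-f'(0)|\le2\,\mathbb E[h^2\wedge|h|]\,\|f\|_*\le C\Lambda\|f\|_*,$$
$$|f''(0)|\le\mathbb E|f''(h)|+\mathbb E|h|\,\|f\|_*\le\mathbb E|f''(h)|+C\sqrt\Lambda\|f\|_*.$$
This proves the first claim. The second follows from $|h(f(h)-f(0))|\le2(h^2\wedge|h|)\|f\|_*$. $\square$

Let $F$ be a $C^3$ function of finitely many values of $m$. Let $\partial_{ij}$ be the derivative in the variable $h_{ij}=h_{ji}$, and let $f_{ij}$ be $G_{ij}F$ viewed as a function of that variable. We have
$$1+zm=\frac1N\sum_{i,j}h_{ij}G_{ij},\qquad\partial_{ij}G_{ij}=-G_{ii}G_{jj}-G_{ij}^2\quad(i\ne j).$$
Applying Lemma 5.1 to each entry, conditionally on the others, gives
$$\mathbb E\Big[\Big(\Pi+\frac{\operatorname{Tr}G^2}{N^2}-\frac2{N^2}\sum_iG_{ii}^2\Big)F\Big]=\frac1{N^2}\sum_{i\ne j}\mathbb E[G_{ij}\partial_{ij}F]+\mathcal E,\tag{5.1}$$
where
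$$|\mathcal E|\le\frac{C\sqrt\Lambda}{N^2}\sum_{i\ne j}\mathbb E|\partial_{ij}^2(G_{ij}F)|+C\Lambda\max_{i,j}\mathbb E\|f_{ij}\|_*.\tag{5.2}$$

For $T=\{i,j\}$, allowing $i=j$, put $Y=Y_{ij}=1+\Gamma_T+|m^{(T)}|$. This variable does not depend on $h_{ij}$. With $\Delta=\partial_{ij}H$ we have $\partial_{ij}^kG=(-1)^kk!\,(G\Delta)^kG$. So (2.3) and (2.6) give, for **every** value of $h_{ij}$,
$$|m-m^{(T)}|\le2\Psi,\qquad|\partial_{ij}^kG_{ij}|\le CY^{k+1}\ \ (0\le k\le3),\qquad|\partial_{ij}^km|\le C\Psi Y^k\ \ (1\le k\le3).\tag{5.3}$$
By Corollary 4.4, $\|Y\|_p\le C_p(1+\Psi)$.

### 5.2 The moment estimate

Assume $N\eta\ge L$, so that $\Psi\le1$. Fix an integer $p\ge4$, a phase $\omega\in\{\pm1,\pm i\}$ and a number $K>0$. Put
$$U=(\operatorname{Re}(\omega\Pi)-K\Lambda)_+,\qquad F=U^p.$$
No constant below depends on $K$, and constants without a subscript $p$ do not depend on $p$. The letter $W$ denotes nonnegative random variables with $\|W\|_q\le C_{p,q}$ for all $q$.

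*The last term of (5.2).* Define $U_T$ like $U$, with $m^{(T)}$ in place of $m$. By (5.3) and the chain rule, for every value of $h_{ij}$,
$$|U-U_T|\le C\Psi Y,\qquad|\partial_{ij}^kF|\le C_pY^6\Psi(U+\Psi)^{p-1}\quad(1\le k\le3).\tag{5.4}$$
Leibniz's rule and then Young's inequality give
$$\|f_{ij}\|_*\le CY^4U_T^p+C_pY^{C_p}\sum_{l=1}^p\Psi^lU_T^{p-l}\le CY^4U_T^p+C_pY^{C_p}\Psi^p.$$
The variable $U_T$ is determined by $H^{(T)}$. On $\Omega_\eta^T$ we have $\mathbb E_TY^4\le C$, by Lemma 3.2(b) and (2.5). On the complement we use $U_T\le CY^2$, Cauchy–Schwarz and Proposition 4.3 to get
$$\mathbb E[Y^4U_T^p;(\Omega_\eta^T)^c]\le C_p\,\mathbb P(\Omega_\eta^c)^{1/2}\le C_p\Psi^p.$$
Finally, $U_T^p\le2U^p+C_p(\Psi Y)^p$. Therefore
$$\mathbb E\|f_{ij}\|_*\le C\,\mathbb EU^p+C_p\Psi^p.\tag{5.5}$$

*The first term of (5.2).* Let $\theta_{ij}=|G_{ij}|+\eta|(G^2)_{ij}|$. Ward's identity gives
$$N^{-2}\sum_{i,j}\theta_{ij}^2\le4\Psi|m|.\tag{5.6}$$
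For $i\ne j$,
$$\partial_{ij}^2G_{ij}=6G_{ii}G_{jj}G_{ij}+2G_{ij}^3,\qquad|\partial_{ij}m|=\frac2N|(G^2)_{ij}|\le2\Psi\theta_{ij}.$$
So each term of $\partial_{ij}^2(G_{ij}F)$ contains a factor $G_{ij}$ or $\partial_{ij}m$. With (5.3) and (5.4) this gives
$$|\partial_{ij}^2(G_{ij}F)|\le C_p\theta_{ij}Y_{ij}^6(U^p+\Psi^p).$$
By Cauchy–Schwarz in $(i,j)$ and (5.6), the first term of (5.2) is at most
$$\mathbb E\big[\sqrt{\Lambda\Psi}\,W(U^p+\Psi^p)\big]\le\mathbb E\big[(\Lambda+\Psi W^2)(U^p+\Psi^p)\big].\tag{5.7}$$

*The other terms of (5.1).* By (5.6),
$$\frac F{N^2}\Big|\operatorname{Tr}G^2-2\sum_iG_{ii}^2\Big|+\frac1{N^2}\sum_{i\ne j}|G_{ij}\partial_{ij}F|\le W(\Psi U^p+\Psi^2U^{p-1}).\tag{5.8}$$

*Conclusion.* By the definition of $U$, we have $\operatorname{Re}(\omega\Pi)F=U^{p+1}+K\Lambda U^p$. Inserting (5.5), (5.7) and (5.8) into (5.1) yields
$$\mathbb EU^{p+1}+K\Lambda\,\mathbb EU^p\le C_*\Lambda\,\mathbb EU^p+C_p\Lambda\Psi^p+\Psi\,\mathbb E[W(U^p+\Psi^p)],$$
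with $C_*$ independent of $p$ and $K$. Choose $K=C_*+1$. Since $\Psi WU^p\le\frac12U^{p+1}+C_p(\Psi W)^{p+1}$, we obtain
$$\tfrac12\mathbb EU^{p+1}+\Lambda\,\mathbb EU^p\le C_p(\Lambda+\Psi)\Psi^p.$$
Use the first term on the left if $\Lambda\le\Psi$, and the second otherwise. In both cases $\|U\|_p\le C_p\Psi$.

Since $|\Pi|\le2\max_\omega\operatorname{Re}(\omega\Pi)$, the bound (2.2) proves (1.1) for integers $p\ge4$, and hence for all $p\ge1$.

For (1.2), apply Markov's inequality with large $p$ on a grid of mesh $N^{-4}$. Then use that $m-m_{sc}$ is $2N^2$-Lipschitz on $\{\eta\ge1/N\}$. $\square$

## 6. Proof of Theorem 1.3

Take $z=i$, so that $\|G\|\le1$ and $m_{sc}=ia$ with $a\in(0,1)$. Let $h=h_{12}$ and $\Lambda'=N\mathbb E[h^4\wedge h^2]$. Then $N\Lambda'=\mathbb E[X^4\wedge NX^2]\to\infty$. Consequently $\Lambda\le2\Lambda'+2/N\le3\Lambda'$ for large $N$.

Let $g(x)$ be $G_{12}$ evaluated at $h_{12}=x$. It satisfies $|g|\le1$ and $\|g\|_*\le C$. Put
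$$\zeta(x)=\tfrac x2\big(g(x)-g(-x)\big)-x^2g'(0),\qquad\text{so that }|\zeta(x)|\le C(x^4\wedge x^2).$$
By symmetry of $h$, we have $\mathbb Ehg(h)=\mathbb E\zeta(h)+N^{-1}\mathbb Eg'(0)$. Taylor's formula, exchangeability and Ward's identity give $\mathbb Eh_{11}G_{11}=O(1/N)$ and
$$\mathbb Eg'(0)=\mathbb Eg'(h)+O(1/N)=-\mathbb Em^2+O(1/N).$$
Since $\mathbb E(1+zm)=(N-1)\mathbb Ehg(h)+\mathbb Eh_{11}G_{11}$, we get
$$\mathbb E\Pi=(N-1)\mathbb E\zeta(h)+O(1/N).\tag{6.1}$$

Lemma 4.2 with $\eta=M=1$ and $\tau=0$ shows that $\mathbb E|G_{11}-m_{sc}|=\mathbb EQ\to0$. Also $\mathbb E|G_{12}|^2\le1/(N-1)$, and setting $h_{12}=0$ changes $G$ by at most $|h_{12}|$ in norm. So the $\{1,2\}$ block $R$ of $G$ at $h_{12}=0$ converges in probability to $ia$ times the identity.

We have $g(x)=[R(1+xJR)^{-1}]_{12}$ with $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Hence $g$ converges in probability, in $C^3$ on compact sets, to $g_0(x)=a^2x/(1+a^2x^2)$. The function corresponding to $\zeta$ for $g_0$ is
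$$\zeta_0(x)=-\frac{a^4x^4}{1+a^2x^2}\le-c(x^4\wedge x^2).$$

The variable $\sup_{x\ne0}|\zeta(x)-\zeta_0(x)|/(x^4\wedge x^2)$ is bounded and independent of $h$. It tends to zero in probability. Indeed, on $|x|\le x_1$ this follows from the $C^3$ convergence. On $|x|>x_1\ge1$ the ratio is at most $|g'(0)-g_0'(0)|+2/x_1$.

So (6.1) gives $\mathbb E\Pi=(N-1)\mathbb E\zeta_0(h)+o(\Lambda')$, and therefore $|\mathbb E\Pi|\ge c\Lambda'$. Finally, $|\Pi|\le3|m-m_{sc}|$. $\square$

## 7. Delocalization and universality

**Proof of Theorem 1.4(a) and (b).** If the eigenvalue of $u$ is within $\eta$ of $E$, then
$$|u_i|^2\le2\eta\operatorname{Im}G_{ii}(E+i\eta)\le2\eta\,\Gamma_{\{i\}}(E+i\eta).$$
Take a union bound over $i$ and over a grid in $I$ of mesh $1/N$. For (a), use $\eta=1/N$, Corollary 4.4 and Markov's inequality. For (b), use $\eta=C_D(\log N)/N$, Proposition 4.3, (2.4) and Lemma 3.2(c). $\square$

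For (c) we use the following special case of [5, Theorem 1.9], with $\beta=1$.

**Criterion (Bourgade–Huang).** Let $\mathcal P_N$ be a random configuration of $N$ real points, let $c_N\in\mathbb R$, and put $s(w)=c_N+\sum_{x\in\mathcal P_N}(x-w)^{-1}$. Suppose that for every $n\ge1$, uniformly for $w_1,\dots,w_n$ in compact subsets of $\mathbb C\setminus\mathbb R$,
$$\mathbb E\Big[\big(s'(w_1)+s(w_1)^2+1\big)\prod_{l=2}^ns(w_l)\Big]+2\sum_{l=2}^n\mathbb E\Big[\partial_{w_l}\frac{s(w_1)-s(w_l)}{w_1-w_l}\prod_{k\ne1,l}s(w_k)\Big]\to0.\tag{7.1}$$
Then $\mathcal P_N$ converges in distribution, in the vague topology, to $\mathrm{Sine}_1$ with intensity $1/\pi$.

**Proof of Theorem 1.4(c).** Let $\mathcal P_N=\{N\sigma(\lambda_j-E)\}$ and $c_N=E/(2\sigma)$. With $z_l=E+w_l/(N\sigma)$, we have $s(w_l)=(m(z_l)+E/2)/\sigma$. Apply (5.1) at $z=z_1$ with $F=\prod_{l\ge2}s(w_l)$.

We use the preceding estimates with $\kappa/2$ in place of $\kappa$. They extend to the lower half-plane by conjugation. Since $N|\operatorname{Im}z_l|\asymp1$, (5.3) bounds $\|f_{ij}\|_*$ by a fixed polynomial in the variables $Y_{ij}(z_l)$. These have bounded moments by Corollary 4.4. Thus $\mathcal E=O(\sqrt\Lambda)$.

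With errors measured in any $L^p$, we have $N^{-2}\sum_iG_{ii}(z_1)^2=O(1/N)$ and
$$\Pi(z_1)=\sigma^2\big(s(w_1)^2+1\big)+O(1/N),\qquad N^{-2}\operatorname{Tr}G(z_1)^2=\sigma^2s'(w_1).$$
For $i\ne j$ we have $\partial_{ij}s(w_l)=-2(G(z_l)^2)_{ij}/(N\sigma)$. Using (2.6) to bound the missing diagonal terms,
$$\frac1{N^2}\sum_{i\ne j}G_{ij}(z_1)\partial_{ij}s(w_l)=-\frac{2\operatorname{Tr}\big(G(z_1)G(z_l)^2\big)}{N^3\sigma}+O(1/N)=-2\sigma^2\partial_{w_l}\frac{s(w_1)-s(w_l)}{w_1-w_l}+O(1/N).$$
Dividing (5.1) by $\sigma^2$ shows that the left side of (7.1) is $O(\sqrt\Lambda)$, uniformly on compact sets. The criterion applies. $\square$

**Proof of Corollary 1.5.** Let $e=N^{-1/2}(1,\dots,1)^{\mathsf T}$, $t=N\mathsf p/\sqrt d\ge\sqrt d$, and $\hat H=H+t\,ee^{\mathsf T}$. Then $A/\sqrt d=\hat H-\mathsf p/\sqrt d$. The scalar shift tends to zero, $\kappa$ is arbitrary, and $E$ may depend on $N$. So it suffices to treat $\hat H$. We mark its quantities with hats.

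For $R=G^{(S)}$ we have
$$\hat G^{(S)}-R=-\frac{Ree^{\mathsf T}R}{t^{-1}+e^{\mathsf T}Re},\qquad\|Re\|^2=\frac{\operatorname{Im}e^{\mathsf T}Re}\eta.$$
Hence $\hat Q^{(S)}\le Q^{(S)}+\Psi$. On the original event $\Omega_\eta^S$, the bound (3.1) for $\hat H$ becomes $\rho/8+2\Psi\le\rho/4$, which still holds. Lemma 3.1 allows deterministic shifts of the entries. Thus Lemma 3.2 holds for $\hat\Gamma$ on $\Omega^S_\eta$. Combined with Proposition 4.3 for $H$, this gives Corollary 4.4 and Theorem 1.4(b) for $\hat H$, by the same proofs.

For universality, the only further change is the last term in
$$1+z\hat m=\frac1N\sum_{i,j}h_{ij}\hat G_{ij}+\frac tNe^{\mathsf T}\hat Ge.$$
We have $t\,e^{\mathsf T}\hat Ge=1-(1+t\,e^{\mathsf T}Ge)^{-1}$. By Cauchy–Schwarz, $\operatorname{Im}e^{\mathsf T}Ge=\eta\|Ge\|^2\ge\eta/\|(H-z)e\|^2$. Therefore
$$\Big|\frac tNe^{\mathsf T}\hat Ge\Big|\le\frac1N+\frac{\|(H-z)e\|^2}{tN\eta}.$$
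By Jensen's inequality, $\mathbb E\|He\|^4\le\max_i\mathbb E(\sum_jh_{ij})^4\le4$. So for $N\eta\asymp1$ the extra term is $O(d^{-1/2})$ in $L^2$. Since $F$ is bounded in $L^2$, (7.1) holds for $\hat H$. $\square$

## 8. Proof of Proposition 1.1

**(1)** We have
$$\Lambda\le C/N+2\max_{i<j}\mathbb E\big[X_{ij}^2(1\wedge X_{ij}^2/N)\big].$$
This tends to zero by uniform integrability. It is $O(N^{1-q/2})$ under a bounded $q$-th moment. Uniform integrability also gives $x_0$ with $\mathbb E[\tilde X_{ij}^2\wedge x_0^2]\ge1$ for all $i<j$. Hence $\Phi(\lambda)\ge\lambda$ for $\lambda\le N/x_0^2$, which is (H3).

**(2)** Write $b=b_N$ and $h=X/b$. Potter's bound for slowly varying functions gives $\ell(y)/\ell(x)\le C(y/x)^{1/2}$ for $y\ge x\ge x_0$. By the choice of $b$, $N\mathbb E[h^2;|h|\le1]\to1$. For every $\delta\in(0,1)$,
$$N\mathbb E[h^4;|h|\le1]\le\frac N{b^2}\big(\delta^2\ell(b)+\ell(b)-\ell(\delta b)\big)\to\delta^2.$$
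By Potter's bound and dominated convergence,
$$N\mathbb E[|h|;|h|>1]\le\frac N{b^2}\sum_{k\ge0}2^{-k}\big(\ell(2^{k+1}b)-\ell(2^kb)\big)\to0.$$
These estimates also show that the diagonal term in $\Lambda$ is $O(1/N)$. This proves (H1).

Let $X'$ be an independent copy of $X$. Since $\mathbb EX=0$, after enlarging $x_0$ we have, for $x\ge x_0$,
$$\mathbb E[(X-X')^2\wedge x^2]\ge\tfrac14\mathbb E[(X-X')^2;|X|,|X'|\le x]\ge\tfrac14\ell(x).$$
Taking $x=b/\sqrt\lambda$ gives
$$\Phi(\lambda)\ge c\lambda\,\frac{\ell(b/\sqrt\lambda)}{\ell(b)}\ge c\lambda^{3/4}\qquad(1\le\lambda\le b^2/x_0^2).$$
As $b^2\ge cN$ and $\Phi$ is nondecreasing, $\Phi(\lambda)\ge c\lambda^{3/4}$ for all $1\le\lambda\le N$ and large $N$. This proves (H2).

**(3)** For large $N$ and $i\ne j$, we have $|h_{ij}|\le d^{-1/2}\le1$ and $N\mathbb Eh_{ij}^2=1$, while $h_{ii}=0$. Hence $\Lambda\le1/N+1/d$. A direct computation gives $\Phi(\lambda)=2\min(\lambda,d)$. $\square$

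## References

1. A. Aggarwal, *Bulk universality for generalized Wigner matrices with few moments*, Probab. Theory Related Fields 173 (2019); arXiv:1612.00421.
2. R. Bauerschmidt, A. Knowles, H.-T. Yau, *Local semicircle law for random regular graphs*, Comm. Pure Appl. Math. 70 (2017).
3. G. Ben Arous, A. Guionnet, *The spectrum of heavy tailed random matrices*, Comm. Math. Phys. 278 (2008).
4. C. Bordenave, A. Guionnet, *Localization and delocalization of eigenvectors for heavy-tailed random matrices*, Probab. Theory Related Fields 157 (2013).
5. P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617 (2026).
6. C. Cacciapuoti, A. Maltsev, B. Schlein, *Bounds for the Stieltjes transform and the density of states of Wigner matrices*, Probab. Theory Related Fields 163 (2015).
7. L. Erdős, B. Schlein, H.-T. Yau, *Local semicircle law and complete delocalization for Wigner random matrices*, Comm. Math. Phys. 287 (2009); and *Wegner estimate and level repulsion for Wigner random matrices*, Int. Math. Res. Not. (2010).
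8. L. Erdős, H.-T. Yau, J. Yin, *Rigidity of eigenvalues of generalized Wigner matrices*, Adv. Math. 229 (2012).
9. F. Götze, A. Naumov, A. Tikhomirov, *Local semicircle law under fourth moment condition*, arXiv:1904.08723 (2019).
10. Y. He, A. Knowles, M. Marcozzi, *Local law and complete eigenvector delocalization for supercritical Erdős–Rényi graphs*, Ann. Probab. 47 (2019).
11. Y. He, A. Knowles, R. Rosenthal, *Isotropic self-consistent equations for mean-field random matrices*, Probab. Theory Related Fields 171 (2018).
12. J. Henheik, A. Knowles, *Bernoulli flow for Erdős–Rényi graphs*, arXiv:2609.15566 (2026).
13. K. Johansson, *Universality for certain Hermitian Wigner matrices under weak moment conditions*, Ann. Inst. H. Poincaré Probab. Statist. 48 (2012).
14. J. O. Lee, K. Schnelli, *Local law and Tracy–Widom limit for sparse random matrices*, Probab. Theory Related Fields 171 (2018).
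15. P. von Soosten, S. Warzel, *Random characteristics for Wigner matrices*, Electron. Commun. Probab. 24 (2019).
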